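\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{question}[Th]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Fact}[Th]{Fact}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\GL}{\op{GL}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\GQ}{\op{G}_{\Q,\{p\}}}
\newcommand{\GK}{\op{G}_{K,\{p\}}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\wt}{\op{wt}}
\newcommand{\gr}{\op{gr}}
\newcommand{\PS}{\op{PS}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
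\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bH}{\mathbf{H}}

\title[Automorphy of representations ramified at one prime]{$p$-adic automorphy of Galois representations ramified at one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 4$ be even and let $p>n+1$ be a prime with $p\equiv n+1\pmod{2n}$. We show that uncountably many representations $\rho:\op{Gal}(\bar{\Q}/\Q)\to\GL_n(\Z_p)$ with open image, unramified at all primes $\ell\neq p$, arise from the completed Hecke algebra of $\GL_n(\Z)$. In fact the spectrum of this Hecke algebra contains a whole component of a Galois deformation space, of the dimension $n^2/2+2$ predicted by Calegari and Emerton. The residual representation has image in the diagonal torus. When its deformation problem is unobstructed, for instance when $p$ is regular, we prove that $R^{\op{red}}=\TT^{\op{red}}$, so that every lift is $p$-adically automorphic. The proof uses an infinite fern which needs only one classical point.
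\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be an odd prime and let $\GQ$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$. For regular primes which are large relative to $n$, Greenberg \cite{Greenberg} constructed continuous representations
\[\rho:\GQ\to\GL_n(\Z_p)\]
with open image. Ray \cite{Ray} treated many irregular primes, by lifting a sum of powers of the mod-$p$ cyclotomic character $\bar\chi$ whose deformation problem is unobstructed. See \cite{Maire,Ray2} for further existence results. These constructions are purely Galois theoretic. For $n>2$ the representations are not self-dual up to twist, and since they vary in uncountable families, almost none of them belong to classical automorphic forms.

However, Scholze \cite{Scholze} has attached Galois representations to torsion classes in the homology of the subgroups of $\GL_n(\Z)$ of $p$-power level. Let $\TT$ be the completed Hecke algebra of these homology groups (see Section \ref{s3}). We say that $\rho$ is \textit{$p$-adically automorphic} if its semisimplification is attached to a continuous homomorphism $\TT\to\bar{\Z}_p$.

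\begin{question}\label{question}
Are Galois representations which have open image and are ramified only at $p$ ever $p$-adically automorphic when $n>2$? If so, can one show this for all lifts of a given residual representation?
\end{question}

The conjectures of Calegari and Emerton \cite{CE,Emerton} predict that the local factors of $\TT$ are the deformation rings of odd residual representations, and that they have Krull dimension
\[1+\dim B-\ell_0,\qquad \dim B=\tfrac{n(n+1)}{2},\quad \ell_0=\lfloor\tfrac{n-1}{2}\rfloor.\]
For even $n$ this number is $n^2/2+2$. For $n=2$, results of this kind go back to the infinite fern of Gouv\^ea and Mazur \cite{GM} and to B\"ockle \cite{Bockle}. Chenevier \cite{Ch11} extended the fern to unitary groups. In these cases the defect $\ell_0$ is zero, and one shows that classical points are Zariski dense. When $\ell_0>0$, classical points are expected to be sparse \cite{APS,CM}. Gee and Newton \cite{GN} obtain an $R=\TT$ theorem in positive defect, assuming conjectures on local-global compatibility, on the vanishing of homology, and on the size of mod-$p$ Hecke eigenspaces. We prove the following without such assumptions.

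\begin{Th}\label{main}
Let $n\geq 4$ be even and let $p=n\nu+1$ be a prime, where $\nu\geq 3$ is odd. Let
\[\bar\rho=1\oplus\bar\chi^{\nu}\oplus\bar\chi^{2\nu}\oplus\dots\oplus\bar\chi^{(n-1)\nu},\]
and let $R$ be the universal deformation ring of the pseudocharacter $\op{tr}\bar\rho$ of $\GQ$. Then $\bar\rho$ is attached to a maximal ideal $\fm$ of $\TT$, and the following hold.
\begin{enumerate}
\item The closed subset $\op{Spec}\TT_\fm^{\op{red}}$ of $\op{Spec}R$ contains an irreducible component of $\op{Spec}R$ of dimension $n^2/2+2$. In particular, $\dim\TT_\fm\geq 1+\dim B-\ell_0$.
\item There are uncountably many non-isomorphic $p$-adically automorphic representations $\GQ\to\GL_n(\Z_p)$ with open image.
\end{enumerate}
\end{Th}

For each even $n\geq4$ the theorem applies to a set of primes of positive density, with no regularity hypothesis. Let $\mathcal{C}$ be the class group of $\Q(\mu_p)$ tensored with $\F_p$, and let $\mathcal{C}(\bar\chi^i)$ denote its eigenspaces. Under the condition used in \cite{Ray}, the second part of Question \ref{question} has a complete answer.

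\begin{Th}\label{main2}
In the setting of Theorem \ref{main}, assume that $\mathcal{C}(\bar\chi^{p-j\nu})=0$ for $0<j<n$. Then
\[R^{\op{red}}\xrightarrow{\ \sim\ }\TT_\fm^{\op{red}},\]
and this ring is a domain of dimension $n^2/2+2$. Every continuous representation $\GQ\to\GL_n(\bar{\Z}_p)$ whose reduction has semisimplification $\bar\rho$ is $p$-adically automorphic.
\end{Th}

The hypothesis holds whenever $p$ is regular. For example, the theorem applies to $(n,p)=(4,13)$, $(6,19)$, $(8,41)$ and $(10,31)$, where the Hecke algebra has dimension $10$, $20$, $34$ and $52$. It imposes no condition of self-duality and no condition at $p$. We do not treat odd $n$ or other diagonal residual representations. Our choice of $\bar\rho$ is dictated by the first point of the fern, which is induced from a Hecke character of a subfield of $\Q(\mu_p)$. There Leopoldt's conjecture supplies the transversality that we need.

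One ingredient is that points of the eigenvariety of $\GL_n$ are trianguline. Over CM fields, a result of this kind is due to McDonald \cite{McDonald}, and ordinary classes over $\Q$ are treated in \cite{BGW}. Both assume residual irreducibility, so we prove the statement we need. Like these authors, we use the boundary of a Shimura variety and the degree shifting idea of \cite{ACC}. The filtration used there is modelled on \cite{Hauseux}. We rely on the vanishing theorem of Yang and Zhu \cite{YZ} and, as \cite{Scholze} does over $\Q$, on Arthur's classification \cite{Arthur} for symplectic groups.

\section{The global deformation problem}\label{s2}

Fix $n,p,\bar\rho$ and $R$ as in Theorem \ref{main}, and set
\[\ell_0=n/2-1,\qquad e=n-\ell_0=n/2+1.\]
Let $\X$ be the rigid generic fibre of $\op{Spf}R$. As $\bar\rho$ is multiplicity free, $\X$ carries a universal family of representations near each absolutely irreducible point $\rho\in\X(\Q_p)$. The tangent space at $\rho$ is
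\[V:=H^1(\GQ,\op{Ad}\rho).\]
Complex conjugation has trace zero because $\nu$ is odd. Hence if $H^2(\GQ,\op{Ad}\rho)=0$, then $\X$ is smooth at $\rho$ of dimension $1+n^2/2$. The proof of Theorem \ref{main} has three steps.
\begin{enumerate}
\item In this section we study $e$-dimensional families of trianguline points of $\X$, called \textit{leaves}. Two leaves cross where the difference of two consecutive Sen weights is a positive integer. We show that a collection of leaves which is closed under crossing is Zariski dense in a component of $\X$.
\item In Section \ref{s3} we show that automorphy spreads along leaves and through crossings.
\item In Section \ref{s4} we construct one automorphic point to start from.
\end{enumerate}

Let $\cR$ be the Robba ring, let $t=\log(1+T)$, and let $D(\rho)$ be the $(\varphi,\Gamma)$-module of $\rho|_{\op{G}_{\Q_p}}$. Let $\cT$ be the rigid space of characters of $\Q_p^\times$. Write $x$ for the identity character and $\epsilon=x|x|$. We normalize class field theory so that the cyclotomic character $\chi$ corresponds to $\epsilon$ at $p$ and to $|\cdot|_\ell$ at $\ell\neq p$. A character $\gamma$ has a weight $\wt\gamma$, with $\wt x=1$, and this lies in $\Z_p$ if $\gamma$ is $\Q_p$-valued. It defines a module $\cR(\gamma)$ of rank one, and $\cR(x\gamma)=t\cR(\gamma)$.

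We call $\gamma$ \textit{generic} if it is not of the form $x^k$ or $x^k\epsilon^{\pm1}$ with $k\in\Z$. We call $\delta\in\cT^n$ generic if $\delta_i/\delta_j$ is generic for all $i\neq j$. These are Zariski open conditions.

\begin{Fact}[\cite{Colmez}, {\cite[\S\S4.4, 6.2]{KPX}}]\label{rankone}
Let $\gamma$ be generic.
\begin{enumerate}
\item The groups $H^0$ and $H^2$ of $\cR(\gamma)$ vanish and $H^1$ is a line. Thus $H^1$ is exact on successive extensions of such modules. In families it is a vector bundle which commutes with base change.
\item For $k\geq1$, the map $H^1(\cR(\gamma))\to H^1(\cR(x^{-k}\gamma))$ is zero if $\wt\gamma\in\{1,\dots,k\}$, and is bijective otherwise.
\end{enumerate}
\end{Fact}

A \textit{triangulation} of parameter $\delta$ is a full flag $\cF_\bullet$ of saturated submodules with $\gr_i=\cF_i/\cF_{i-1}\simeq\cR(\delta_i)$. For $m\in\Z^n$, set $\delta x^m=(\delta_ix^{m_i})_i$. Write $m\succeq0$ (resp.\ $m\preceq0$) if every partial sum $m_1+\dots+m_i$ is $\geq0$ (resp.\ $\leq 0$). For a given generic $\delta$, a module has at most one triangulation whose parameter is of the form $\delta x^m$.

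\begin{Lemma}\label{closed}
Let $D$ be a family of $(\varphi,\Gamma)$-modules over a reduced rigid space, and let $\delta$ be a family of parameters. Suppose that on a Zariski dense set of points, $\delta$ is generic and is the parameter of a triangulation of $D$. Then at every point, $D$ has a triangulation of parameter $\delta x^m$ for some $m\preceq0$.
\end{Lemma}

\begin{proof}
By \cite[Corollary 6.3.10]{KPX}, after a proper birational base change, $D[1/t]$ locally has a filtration with graded pieces $\cR(\delta_i)[1/t]$. On a dense Zariski open set it comes from a triangulation of parameter $\delta$. The induced map $\cR(\delta_1\cdots\delta_i)\to\bigwedge^iD[1/t]$ lands in $\bigwedge^iD$ on this open set, hence everywhere. At any point, intersecting the filtration with $D$ gives a triangulation $\cF$ of parameter $\delta x^m$, and $\cR(\delta_1\cdots\delta_i)$ embeds in $\det\cF_i$. Thus $m\preceq0$.
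\end{proof}

\begin{Def}
A \textit{trianguline pair} $y=(\rho,\delta)$ consists of an absolutely irreducible $\rho\in\X(\Q_p)$ and the parameter $\delta$ of a triangulation $\cF$ of $D(\rho)$, where $\delta$ is generic and $\Q_p$-valued, and the weights $\kappa_i=\wt\delta_i$ are distinct. We write $D_i=\cF_{i+1}/\cF_{i-1}$, an extension of $\gr_{i+1}$ by $\gr_i$.
\end{Def}

The $\kappa_i$ are simple roots of the Sen polynomial, so they extend to analytic functions on $\X$ near $\rho$. Their differentials $d\kappa_i$ are linear forms on $V$.

Let $\g=\op{End}_{\cR}D(\rho)$. Consider a set of matrix positions $(b,a)$ which contains the diagonal and is stable under moving up and to the right. The endomorphisms supported on this set, in a basis adapted to $\cF$, form a $(\varphi,\Gamma)$-submodule $\fa$ of $\g$. The position $(b,a)$ contributes the subquotient $\cR(\delta_b/\delta_a)$. Set
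\[V(\fa):=\ker\left(V\to H^1(\g/\fa)\right).\]
For $h\geq0$, let $\g_h$ be given by the positions with $b-a\leq h$. Let $\g_{h,i}$ be obtained from $\g_h$ by adding the position $(i+h+1,i)$. We say that $y$ is \textit{transverse} if $V\to H^1(\g/\g_0)$ is surjective. In that case $V(\fa^+)/V(\fa^-)=H^1(\fa^+/\fa^-)$ for all $\fa^-\subseteq\fa^+$ as above.

\begin{Fact}\label{leaf}
Let $y$ be a trianguline pair. The points $(\rho',\delta')\in\X\times\cT^n$ near $y$ for which $\delta'$ is the parameter of a triangulation of $D(\rho')$ form a closed analytic germ $\cL$, called the \textit{leaf} of $y$. The triangulation varies analytically on $\cL$, and the tangent space of $\cL$ injects into $V(\g_0)$. If $y$ is transverse and $H^2(\GQ,\op{Ad}\rho)=0$, then $\cL$ is smooth with tangent space $V(\g_0)$, of dimension $1+n^2/2-\binom n2=e$.
\end{Fact}

Indeed, $\cL$ is the pullback of the smooth Zariski open locus $U_{\op{tri}}$ in the trianguline variety $X_{\op{tri}}$ \cite[Th\'eor\`eme 2.6]{BHS}. At $y$, this locus is immersed in the local deformation space with normal space $H^1(\g/\g_0)$, by \cite[\S2.3]{BC} and a comparison of dimensions.

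\begin{Lemma}\label{twin}
Let $y$ be a trianguline pair such that $k=\kappa_i-\kappa_{i+1}$ is a positive integer and $D_i$ is non-split.
\begin{enumerate}
\item There is a triangulation $\cF'$ which differs from $\cF$ only in the $i$-th step, with parameter
\[\delta'=(\delta_1,\dots,\delta_{i-1},\,x^k\delta_{i+1},\,x^{-k}\delta_i,\,\delta_{i+2},\dots,\delta_n).\]
The extension $D_i$ is non-split for $\cF'$ too.
\item Let $j\neq i,i+1$. The rank one steps of $\cF$ and $\cF'$ in $D_i$ define two lines in the plane $H^1(\Hom(\gr_j,D_i))$, which coincide if and only if $\kappa_i-\kappa_j\in\{1,\dots,k\}$. Dually, they define two lines in $H^1(\Hom(D_i,\gr_j))$, which coincide if and only if $\kappa_j-\kappa_{i+1}\in\{1,\dots,k\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Fact \ref{rankone}, $D_i$ splits over $t^k\gr_{i+1}$ but not over $t^{k-1}\gr_{i+1}$. This gives a saturated submodule $\cR(x^k\delta_{i+1})$ of $D_i$. It is not a direct summand, since $\cR(x^{-k}\delta_i)$ has no nonzero map to $D_i$. The first two lines in (2) coincide exactly when $H^1(\cR(x^k\delta_{i+1}/\delta_j))\to H^1(\cR(\delta_{i+1}/\delta_j))$ is zero, so Fact \ref{rankone} applies again. For the other two, use $D_i^\vee$.
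\end{proof}

We call $(\rho,\delta')$ the \textit{$i$-th twin} of $y$, and use primes for the objects attached to it. Its weights are again $\kappa_1,\dots,\kappa_n$.

We compare the filtrations of $\g$ given by $\cF$ and $\cF'$. Let $h\geq1$ and $j=i+h+1\leq n$. Define $\fa^-\subset\g_h\subset\fa^+$ by removing the positions $(j,i+1)$ and $(i,i-h)$, and by adding the positions $(j,i)$ and $(i+1,i-h)$, respectively. Terms involving $i-h$ are omitted if $i\leq h$. The modules $\fa^\pm$ do not depend on the $i$-th step of the flag, and
\begin{equation}\label{string}
\fa^+/\fa^-=\Hom(D_i,\gr_j)\oplus\Hom(\gr_{i-h},D_i).
\end{equation}
In each summand, $H^1(\g_h/\fa^-)$ and $H^1(\g'_h/\fa^-)$ are the two lines of Lemma \ref{twin}.

For $h=0$, both $\g_0$ and $\g'_0$ lie in $\g_{0,i}$. A vector $v\in V(\g_{0,i})$ has a class $o(v)\in H^1(\cR(\delta_{i+1}/\delta_i))$, which vanishes exactly when $v\in V(\g_0)$. Let $\xi\in H^1(\cR(\delta_i/\delta_{i+1}))$ be the class of $D_i$. We use the Bloch--Kato maps $\log$ and $\exp^*$ for $(\varphi,\Gamma)$-modules \cite[\S2]{Nakamura}.

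\begin{Lemma}\label{formula}
In the situation of Lemma \ref{twin}, every $v\in V(\g'_0)$ satisfies
\[(d\kappa_i-d\kappa_{i+1})(v)=\pm\log(\xi)\cdot\exp^*(o(v)),\]
where the sign depends only on conventions.
\end{Lemma}

\begin{proof}
After a twist, $D_i$ is de Rham. Choose a basis $e_1,e_2$ of $D_{\op{dR}}(D_i)$ such that $e_1$ belongs to $\cF$ and $e_2$ belongs to $\cF'$. The Hodge line is spanned by $e_2+Le_1$, where $L=\pm\log\xi\neq0$. The vector $v$ induces a deformation of $D_i$. Let $A\in\op{Fil}^0\op{End}D_{\op{dR}}(D_i)$ be its image under $\exp^*$. Up to a common sign, the eigenvalues of $A$ on the Hodge line and on the quotient by it are $a_2=d\kappa_{i+1}(v)$ and $a_1=d\kappa_i(v)$. Since $v$ preserves $\cF'$, we have $Ae_2=a_1e_2$. Hence $Ae_1=a_2e_1+(a_2-a_1)L^{-1}e_2$. The coefficient of $e_2$ here is $\exp^*(o(v))$.
\end{proof}

\begin{Def}\label{adm}
A trianguline pair $(\rho,\delta)$ is \textit{admissible} if
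\begin{enumerate}
\item $H^2(\GQ,\op{Ad}\rho)=0$ and the pair is transverse,
\item each $D_i$ is non-split,
\item for all distinct $a,b,c$, the forms $d\kappa_a-d\kappa_b$ and $d\kappa_b-d\kappa_c$ are linearly independent on $V(\g_0)$.
\end{enumerate}
\end{Def}

These conditions are open on a leaf. The main point is that they also survive most crossings.

\begin{Prop}\label{cross}
Let $y$ be admissible and let $1\leq i<n$. Then $y$ has arbitrarily small polydisc neighbourhoods $\cL$ in its leaf with the following property. At a Zariski dense set of points of $\cL(\Q_p)$, the $i$-th twin exists and is admissible, $V(\g_0)\neq V(\g'_0)$, and each pair of lines in Lemma \ref{twin}(2) is distinct.
\end{Prop}

\begin{proof}
Put $\alpha=\kappa_i-\kappa_{i+1}$ and $\gamma=\delta_{i+1}/\delta_i$. Take for $\cL$ a small closed polydisc over $\Q_p$ which has $\alpha$ as a coordinate. Choose a positive integer $k_0$, very close to $\alpha(y)$ in $\Z_p$, such that $\gamma=x^{-k_0}$ on $\mu_{p-1}$. Let
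\[k=k_0+(p-1)p^r,\quad r\gg0,\qquad H_k=\{\alpha=k\}\subset\cL.\]
On the polydisc $H_k$ we have $\gamma=x^{-k}$ on $\Z_p^\times$, and the twin varies analytically by Fact \ref{rankone}. Each required property is Zariski open on $H_k$. It therefore suffices to show that, for large $r$, each of them holds at some point of $H_k$.

\textit{Step 1: the lines.} For $j\neq i,i+1$, the function $\kappa_i-\kappa_j$ is nonconstant on $H_k$ by Definition \ref{adm}(3). So the lines of Lemma \ref{twin}(2) are distinct at a general point.

\textit{Step 2: non-splitting.} We need only consider $D'_{i+1}$ and $D'_{i-1}$. The module $\cF_{i+2}/\cF_{i-1}$ has a class in $H^1(\Hom(\gr_{i+2},D_i))$. The extension $D_{i+1}$ splits exactly when this class lies on the line defined by $\cF$, and likewise for $D'_{i+1}$ and $\cF'$. The map $(\alpha,\kappa_i-\kappa_{i+2}):\cL(\Q_p)\to\Z_p^2$ is a submersion. Hence there is a positive integer $a$ such that $(k,a)$ is in its image for all large $r$. Once $k\geq a$, the two lines coincide at the corresponding point, so $D'_{i+1}$ is non-split there. For $D'_{i-1}$, argue dually with $\kappa_{i-1}-\kappa_{i+1}$.

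\textit{Step 3: the space $V(\g'_0)$.} The valuation of $\gamma(p)$ is constant on $\cL$. Let $j_0=\max(0,-v_p(\gamma(p)))$ and $c(j)=(1+p)^j-(1+p)^{j_0}$. The element
\[g=(1+T)^{1+p}-(1+p)^{j_0}(1+T)=\sum_{j\geq0}c(j)\frac{t^j}{j!}\]
is killed by $\psi$. The equation $(1-\gamma(p)\varphi)f=g$ has the solution
\[f=\sum_{j\neq j_0}\frac{c(j)}{1-\gamma(p)p^j}\,\frac{t^j}{j!}\]
in $\cR^+\hat\otimes\mathcal{O}(\cL)$. To see this, solve separately for the first few powers of $t$ and use the geometric series on the remainder. As $\epsilon(p)=1$, the function $f$ gives a $\psi$-invariant element of both $\cR(\gamma)$ and $\cR(\gamma\epsilon)$. We obtain analytic sections $u$ of $H^1(\cR(\gamma))$ and $u'$ of $H^1(\cR(\gamma\epsilon))$ over $\cL$.

On $H_k$, set $z=p^k\gamma(p)$. The dual exponential of the class of a $\psi$-invariant element of $\cR^+(\gamma)$ is found by applying $1-p^{-1}\varphi^{-1}$ to the $\Gamma$-invariant term of its $t$-expansion (\cite[Theorem II.6]{Berger}, \cite[\S2.4, Theorem 3.10]{Nakamura}). Up to a fixed constant, this gives
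\[\exp^*u=\frac{c(k)}{k!}\cdot\frac{1-(pz)^{-1}}{1-z},\qquad\exp^*u'=\frac{c(k-1)}{(k-1)!}\cdot\frac{1-z^{-1}}{1-z/p}.\]
Both are nonzero for large $k$. The product $\log(\xi)\exp^*u'$ is, up to sign, the Tate pairing $\langle\xi,u'\rangle$, which is analytic on $\cL$. Trivialize the line bundle $H^1(\cR(\gamma))$ on $\cL$, so that $o$ becomes a linear form on $V(\g_{0,i})$. Lemma \ref{formula} now says that $d\alpha-\lambda o$ vanishes on $V(\g'_0)$, where
\begin{equation}\label{planch}
\lambda=F\cdot\Phi(z),\qquad\Phi(z)=\frac{(1-pz)(1-z/p)}{(1-z)^2}=1-\frac{(p-1)^2}{p}\cdot\frac{z}{(1-z)^2}.
\end{equation}
Here $F$ is a meromorphic function on $\cL$ which is independent of $k$, and has no zeros or poles on $H_k$ for large $k$.

The form $d\alpha$ is nonzero on $V(\g_0)=\ker o$. Thus $\ker(d\alpha-\lambda o)$ is a hyperplane in $V(\g_{0,i})$, different from $V(\g_0)$. Since $V(\g'_0)$ has codimension at most one in $V(\g_{0,i})$, it equals this hyperplane. In particular it has dimension $e$, so the twin is transverse.

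\textit{Step 4: the weights.} Let $\phi_1,\phi_2$ be two forms as in Definition \ref{adm}(3). Then $\phi_1,\phi_2,o$ are independent on $V(\g_{0,i})$. As $\cL$ is small, some coordinate $B$ of $\phi_1\wedge\phi_2\wedge o$ is a unit on $\cL$. Let $A$ be the same coordinate of $\phi_1\wedge\phi_2\wedge d\alpha$. The forms $\phi_1,\phi_2$ are independent on $V(\g'_0)$ wherever $A\neq\lambda B$.

Suppose that $A=\lambda B$ on $H_k$ for infinitely many $r$. Restrict $A/(BF)-1$ to the $\alpha$-axis, to obtain a meromorphic function $G$ of one variable. By \eqref{planch}, $|G(k)|=Cp^{-k}$ for these $k$, with a constant $C>0$. So $G\neq0$. But $|k-k_0|=p^{-r}\geq1/k$, so $G$ vanishes to infinite order at $k_0$. This is a contradiction.
\end{proof}

\begin{Prop}\label{fern}
Let $\cS$ be a set of admissible pairs such that, for every $y\in\cS$,
\begin{enumerate}
\item $\cS$ contains all $\Q_p$-points of the leaf of $y$ which are close enough to $y$,
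\item $\cS$ contains every admissible twin of $y$.
\end{enumerate}
If $f\in R$ vanishes at $\rho$ for all $(\rho,\delta)\in\cS$, then $f$ vanishes on a neighbourhood in $\X$ of each such $\rho$.
\end{Prop}

\begin{proof}
Let $J\subset R$ be the ideal of all such $f$. We show by induction on $h$ that if $f\in J$, then $df$ kills $V(\g_h)$ at every pair in $\cS$. For $h=0$ this follows from (1).

Assume the claim for $h$. Fix $y\in\cS$ and $i\leq n-h-1$, and take $\cL$ as in Proposition \ref{cross} with $\cL(\Q_p)\subset\cS$. At the points provided by that proposition, both the pair and its twin lie in $\cS$. So $df$ kills $V(\g_h)+V(\g'_h)$. For $h=0$ this sum is $V(\g_{0,i})$. For $h\geq1$ it is $V(\fa^+)$, by \eqref{string} and transversality. In either case $df$ kills $V(\g_{h,i})$. The spaces $V(\g_{h,i})$ form a vector bundle on $\cL$, so the same holds at $y$. Summing over $i$ proves the claim for $h+1$.

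Taking $h=n-1$, we find that $df=0$ at every point of $\cS$. Hence $J$ is stable under all continuous derivations of $R$. These derivations span the tangent space at any smooth point of $\X$. If some $f\in J$ had finite order of vanishing at $\rho$, we could therefore differentiate it repeatedly to obtain an element of $J$ which is nonzero at $\rho$. This is absurd.
\end{proof}

\section{The eigenvariety}\label{s3}

Let $\cH$ be the spherical Hecke algebra of $\GL_n$ over $\Z_p$ at the primes $\ell\neq p$. Let $X_r=\GL_n(\Q)\backslash\GL_n(\mathbb{A})/\op{O}(n)\mathbb{R}_{>0}K(p^r)$, where $K(p^r)$ is the principal congruence subgroup. We define $\TT$ to be the closure of the image of $\cH$ in $\prod_{r,s\geq1}\op{End}H_*(X_r,\Z/p^s)$.

We recall the construction of eigenvarieties in the form given in \cite{KS,Tarrach}. Let $G$ be $\GL_n$ or $\Sp_{2n}$, with lower triangular Borel subgroup $B$ and standard Iwahori subgroup $I$. The characters of the diagonal torus form the space $\cT^n$. Put
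\[\varrho=(0,1,\dots,n-1)\ \text{ for }\GL_n,\qquad\varrho=(-n,\dots,-1)\ \text{ for }\Sp_{2n}.\]
Let $\PS(\delta)$ be the unnormalized locally analytic induction of $\delta\epsilon^{\varrho}$ from $B(\Q_p)$ to $G(\Q_p)$. We use the same shift at $\ell\neq p$. That is, the spherical constituent of the induction of $\delta|\cdot|_\ell^\varrho$ corresponds to the Galois representation $\bigoplus\delta_i$ for $\GL_n$, and to $1\oplus\bigoplus\delta_i^{\pm1}$ for $\Sp_{2n}$.

View $\PS(\delta)$ as the sections of a line bundle on $G(\Q_p)/B(\Q_p)$, and let $\cU$ be the $I$-orbit of the base point. Let $\cA_\delta(g\cU)$ be the space of sections on the ball $g\cU$, and set
\[C(\delta)=\bigoplus_{gI\in G(\Q_p)/I}\cA_\delta(g\cU).\]
If a torus element $\tau$ satisfies $\tau\cU\subseteq\cU$, then $g\cU$ is the disjoint union of the balls $gh\cU$ with $hI\subset I\tau I$. Restriction to these balls defines the Hecke operator $U_\tau$ on $C(\delta)$. Let $U_1,\dots,U_n$ be the operators attached to the standard basis of dominant cocharacters.

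\begin{Fact}[\cite{KS}, {\cite[\S1]{Tarrach}}, \cite{Hansen}]\label{eigen}
The Koszul complex of the operators $U_i-1$ on $C(\delta)$ resolves $\PS(\delta)$, also in families. As $\delta$ varies, the groups
\[\bH_j(\delta):=H_j\left(G(\Z[1/p]),\PS(\delta)\right)\]
are the homology groups of the fibres of a perfect complex on $\cT^n$. The homology sheaves $\bH_j$ of this complex are the finite slope parts of overconvergent homology of level $I$, that is, of homology with coefficients in $\cA_\delta(\cU)$.
\end{Fact}

The same Koszul complex defines such sheaves at any tame level, for the Borel--Serre boundary and its strata, and for relative homology. For $G=\GL_n$, let $\cE$ be the reduced relative spectrum over $\cT^n$ of the Hecke algebra of $\bigoplus_j\bH_j$. Its points over $\delta$ are the eigensystems of $\cH$ in $\bH_*(\delta)$.

\begin{Fact}[{\cite[\S5.4]{Scholze}, \cite[\S5.4]{JN}}]\label{galois}
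\leavevmode
\begin{enumerate}
\item There are continuous pseudocharacters of $\GQ$ over $\TT^{\op{red}}$ and over $\cE$ which match the Hecke operators. In particular $R$ surjects onto $\TT_\fm^{\op{red}}$.
\item Write points of $\cE$ as pairs $(\rho,\delta)$. Then $\rho$ is $p$-adically automorphic, and $\det\rho|_{\op{G}_{\Q_p}}=\prod\delta_i$.
\item An eigensystem in the finite slope homology of the boundary for $\GL_n$ has a reducible Galois representation.
\end{enumerate}
\end{Fact}

In (2) and (3), one reduces the Banach coefficient modules modulo powers of $p$, where they become unions of finite $I$-modules, and applies the Hochschild--Serre spectral sequence. For (3) one then applies Scholze's theorem to the Levi factors of the boundary strata, cf.\ \cite[\S\S3--4]{NT}. The nilpotent ideals which occur have exponent bounded in terms of $n$, so they disappear in the limit. The formula for the determinant comes from the action of the centre.

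Let $N=n(n+1)/2$, and let $q\neq p$ be an odd prime. Let $Y$ be the Borel--Serre compactification of the Siegel modular variety for $\Sp_{2n}$, with principal level $q$ and level $I$ at $p$. A mod-$p$ eigensystem is \textit{generic} at an odd prime $\ell\nmid pq$ if no root of $\op{SO}_{2n+1}$ takes the value $\ell$ on its Satake parameter at $\ell$. The following applies because $p>2n$.

\begin{Fact}[Yang--Zhu \cite{YZ}]\label{YZ}
Localize at an eigensystem which is generic at some $\ell$. Then $H_j(Y,\bar{\F}_p)$ vanishes for $j<N$, and $H_j(Y,\partial Y;\bar{\F}_p)$ vanishes for $j>N$. The same holds at every deeper level at $p$.
\end{Fact}

For $\gamma\in\cT^n$, put $\hat\gamma=(\gamma_1,\dots,\gamma_n,1,\gamma_n^{-1},\dots,\gamma_1^{-1})$.

\begin{Lemma}\label{siegel}
Let $\theta$ be an eigensystem for $\Sp_{2n}$ whose reduction is generic at some $\ell$, and let $\gamma\in\cT^n$ be $\Q_p$-valued on $\Z_p^\times$. Let $(\theta',\gamma')$ be a point of the support of $\bH_{N-1}(\partial Y)$ which is close enough to $(\theta,\gamma)$. Then the semisimple Galois representation $r'$ of $\theta'$ has a triangulation of parameter $\hat\gamma'x^m$ for some $m\preceq0$.
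\end{Lemma}

\begin{proof}
By Fact \ref{YZ}, the localized chain complexes of $Y$ and $(Y,\partial Y)$ in the tower at $p$ are represented by finite projective modules over the Iwasawa algebra of $I$, in degrees $\geq N$ and $\leq N$ respectively. Hence, near $(\theta,\gamma)$, the sheaf $\bH_{N-1}(\partial Y)$ is a quotient of $\bH_N(Y,\partial Y)$, and the latter is torsion-free over weight space. So our points lie on a reduced affinoid eigenvariety $Z$ of bounded slope, each of whose components is finite and surjective over a polydisc around the weight of $\gamma$.

Consider the points $(\theta',\gamma')$ of $Z$ of algebraic weight $\kappa_1\gg\dots\gg\kappa_n\gg0$, lying off any given finite set of hyperplanes. They are Zariski dense, and they are classical by the small slope control theorem \cite[\S3.2]{Hansen}. The Satake parameters $\gamma'_i(p)p^{-\kappa_i}$ have widely separated valuations, so the local component at $p$ is an irreducible unramified principal series. By \cite{Franke}, such a point comes from a cuspidal representation of a Levi subgroup $\prod\GL_{a}\times\Sp_{2b}$. By the purity lemma \cite[Lemme 4.9]{Clozel} and our choice of weight, each $a$ is at most $2$. By \cite{Arthur,CH}, the point has a Galois representation which is crystalline at $p$, with the weights and Frobenius eigenvalues prescribed by $\hat\gamma'$. The corresponding triangulation has parameter exactly $\hat\gamma'$. Otherwise its weights would be permuted, and some step of it would have negative slope.

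By \cite[Proposition 7.1.1]{Ch04}, these representations interpolate to a pseudocharacter on $Z$. By \cite[Lemma 7.8.11]{BC}, it is the trace of a family of representations after a finite cover and a blow-up. Lemma \ref{closed} gives the assertion at every point, for some representation with semisimplification $r'$. Passing to the associated graded and saturating the flag can only enlarge the determinants of its steps. So the assertion holds for $r'$.
\end{proof}

\begin{Prop}\label{lgc}
Let $y=(\rho,\delta)\in\cE$, where $\rho\in\X$ is absolutely irreducible and $\delta$ is generic and $\Q_p$-valued. For every $(\rho',\delta')\in\cE$ close enough to $y$, the module $D(\rho')$ has a triangulation of parameter $\delta'x^m$ with $m\in\Z^n$. If $m\succeq0$, then $m=0$.
\end{Prop}

\begin{proof}
\textit{Step 1: a twist.} Choose an odd prime $q\neq p$ and a Dirichlet character $\eta_0$ modulo $q$ whose order is a prime not dividing $p(p-1)$. Enlarge the coefficient field to contain its values. Let $\eta=\eta_0\langle\chi\rangle^s$ with $s\in\Z_p$, where $\langle\chi\rangle$ is the pro-$p$ part of $\chi$. This is an even character; denote its local components by $\eta_p,\eta_q$. Put
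\[\sigma=\rho\otimes\eta\chi^n,\qquad\beta_i=\delta_i\eta_p\epsilon^n.\]
We choose $s$ outside a countable set, so that no nonempty product of the $\beta_i$, with repetitions allowed, has weight in $\Z$. Let $\theta$ be the eigensystem for $\Sp_{2n}$ corresponding to $\sigma\oplus1\oplus\sigma^\vee$. Its reduction is generic at any odd prime $\ell\nmid pq$ which is a primitive root modulo $p$ and has $\eta_0(\ell)\neq1$. Indeed, the value of each root is either a power of $\ell^\nu$ or lies outside $\F_p$.

Let $P=MU\supset B$ be the Siegel parabolic, with $M=\GL_n$. Let $w$ run over the Weyl elements with $M\cap wBw^{-1}=M\cap B$. Write $U=U_w\times U^w$, where $U_w=U\cap wBw^{-1}$ and $U^w$ is the product of the other root groups. The dimension of $U^w$ takes every value from $0$ to $N$. It is enough to treat points in the support of one sheaf $\bH_j$, and $j\leq\dim X_r=N-1$. Choose $w_0$ with $j+\dim U^{w_0}=N-1$, and put $\gamma=w_0^{-1}\beta$. Then $\gamma$ is a shuffle of $(\beta_1,\dots,\beta_a)$ and $(\beta_n^{-1},\dots,\beta_{a+1}^{-1})$ for some $a$. Identify two copies of $\cT^n$ by $\delta\mapsto\gamma$. We claim that there is a Hecke equivariant injection of localizations
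\begin{equation}\label{inj}
(\bH_j)_y\hookrightarrow\bH_{N-1}(\partial Y)_{(\theta,\gamma)}.
\end{equation}

\textit{Step 2: the Siegel stratum.} Let $Y_P\subset\partial Y$ be the closed stratum of $P$. Its homology has the direct summand
\begin{equation}\label{stratum}
H_*\left(P(\Z[1/p]),(\eta_q\circ\det{}_M)\otimes\PS(\gamma)\right),
\end{equation}
on which Hecke operators act through the Satake map to $M$ (cf.\ \cite[\S3]{NT}). Here and in the rest of this step, $\gamma$ varies in a small affinoid.

We compute \eqref{stratum} with the Koszul complex. Let $Z_w$ be the $P(\Q_p)$-orbit of $w$ in the flag variety. A ball $g\cU$ with $g\in P(\Q_p)wI$ meets $Z_w$, and any other orbit that it meets has larger dimension. So $C(\gamma)$ has a filtration, stable under $P(\Q_p)$ and the $U_i$, whose graded pieces $C_w$ are the sums over the balls of a given type $w$. On $C_w$, the operator $U_\tau$ restricts to the smaller balls and discards those which miss $Z_w$.

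Filter $C_w$ by the order of vanishing along $Z_w$. The operator $U_1\cdots U_n$ rescales each coordinate by a positive power of $p$. On sections of any fixed radius of analyticity which vanish to order $b$, it therefore has spectral radius $O(p^{-b})$, with a constant independent of that radius. For large $b$, the operator $1-U_1\cdots U_n$ is then invertible on the homology of this part, which thus contributes nothing.

The conormal space of $Z_w$ is $\op{Lie}U_w$. So each of the finitely many remaining pieces consists of sections of the bundle on $Z_w$ with fibre $w(\gamma\epsilon^\varrho)\otimes\op{Sym}^b\op{Lie}U_w$, and we filter these bundles by line bundles. The orbit $Z_w$ fibres over the flag variety of $M$, with fibre $U^w(\Q_p)$. Locally on the base, a product of root groups of $U$ acts simply transitively on the fibres. Now
\[H_*\left(\Z[1/p],C_c^{\op{an}}(\Q_p)\right)=H_*\left(\Z,C^{\op{an}}(\Z_p)\right)\]
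is a line in degree one, because the difference operator is surjective with kernel the constants. The group $\Q_p^\times$ acts on this line by $\epsilon$. Hence taking $U(\Z[1/p])$-homology shifts the degree by $\dim U^w$, multiplies the fibre by $\epsilon\circ\det\op{Lie}U^w$, and tensors it with $\bigwedge^*\op{Lie}U_w$. The sum of $w\varrho$ and the roots of $U^w$ is $\varrho$. It follows that \eqref{stratum} is computed by finitely many spectral sequences from the terms
\begin{equation}\label{terms}
\bH_{*-c-\dim U^w}\left((w\gamma)\,\omega\,\eta_p^{-1}\epsilon^{-n}\right)
\end{equation}
for $\GL_n$, with Hecke action twisted by $\eta$. Here $\omega$ runs over the weights of the spaces $\op{Sym}^b\op{Lie}U_w\otimes\bigwedge^c\op{Lie}U_w$.

\textit{Step 3: localization.} Suppose that an eigensystem $\rho_1$ in a term \eqref{terms} lies over $(\theta,\gamma)$. Comparing the action of inertia at $q$ gives $\rho_1=\rho$. By Fact \ref{galois}(2), the product of the entries of $(w\gamma)\omega$ is $\prod\beta_i$. If $w\neq w_0$, then $w\gamma$ has some entries $\beta_i^{-1}$ in place of $\beta_i$, and this contradicts the choice of $s$. Thus $w=w_0$. All roots of $U$ have the same nontrivial restriction to the centre of $M$, so $b=c=0$. Only one term survives, and the localization of \eqref{stratum} in degree $N-1$ is $(\bH_j)_y$.

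The same computation over the boundary of the space for $M$ gives zero, by Fact \ref{galois}(3). Hence the composite $\bH_*(Y_P)\to\bH_*(\partial Y)\to\bH_*(Y_P,\partial Y_P)$ is injective on our localized summand. This proves \eqref{inj}.

\textit{Step 4: conclusion.} Let $(\rho',\delta')$ be a point near $y$ in the support of $\bH_j$, and define $\sigma',\beta',\gamma'$ as in Step 1. The parameter $\hat\gamma'$ is generic. By \eqref{inj} and Lemma \ref{siegel}, $\sigma'\oplus1\oplus\sigma'^\vee$ has a triangulation of parameter $\hat\gamma'x^{\hat m}$ with $\hat m\preceq0$. By genericity, it is a shuffle of triangulations of the three summands. The summand $\sigma'$ receives exactly the entries $\beta'_i$. Otherwise its determinant would show that one of finitely many nonempty products of the $\beta'_i$ lies in $x^\Z$, which is false near $y$.

Thus $\rho'$ has a triangulation of parameter $\delta'x^m$, and $\sigma'^\vee$ carries the dual one. Let $M_i=m_1+\dots+m_i$, so that $M_0=M_n=0$. The first $n$ partial sums of $\hat m$ have the form $M_{a'}+M_{a''}$ with $a'\leq a\leq a''$, and every $M_i$ with $0<i<n$ occurs in one of them. These sums are $\leq0$. If $m\succeq0$, it follows that all $M_i$ vanish.
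\end{proof}

\begin{Cor}\label{cor}
Let $y=(\rho,\delta)$ be a trianguline pair.
\begin{enumerate}
\item If $m\succeq0$ and $m\neq0$, then $(\rho,\delta x^{-m})\notin\cE$.
\item If $y\in\cE$, then a neighbourhood of $y$ in $\cE$ lies in the leaf of $y$.
\end{enumerate}
\end{Cor}

\begin{proof}
Part (1) follows from Proposition \ref{lgc} and the uniqueness of the triangulation. For (2), let $Z$ be an irreducible component through $y$ of a small affinoid neighbourhood. It is not a countable union of proper Zariski closed subsets. So one value of $m$ in Proposition \ref{lgc} occurs on a Zariski dense subset of $Z$. Lemma \ref{closed}, applied to the parameter $\delta x^m$ at the point $y$, gives $m\succeq0$. Hence $m=0$ and $Z$ maps to $X_{\op{tri}}$. Near $y$ it maps to the open subset $U_{\op{tri}}$.
\end{proof}

\begin{Def}
Let $q_0=n^2/4$. For $(\rho,\delta)\in\cE$, let $h_j$ be the dimension of the generalized eigenspace $\bH_j(\delta)_\rho$. The point is \textit{simple} if $h_j=0$ for $j<q_0$, $h_{q_0}=1$ and $h_{q_0+1}\leq n+\ell_0$.
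\end{Def}

At a simple point $y$, the corresponding summand of the perfect complex has a minimal model whose ranks are the $h_j$. So near $y$, the sheaf $\bH_{q_0}$ is the quotient of $\mathcal{O}_{\cT^n}$ by at most $n+\ell_0$ equations. Its reduced support $\cE_y\subseteq\cE$ therefore embeds in $\cT^n$, and
\begin{equation}\label{dim}
\dim\cE_y\geq2n-(n+\ell_0)=e.
\end{equation}
By semicontinuity, the points of $\cE_y$ near $y$ are simple.

\begin{Prop}\label{spread}
The set $\cS$ of admissible pairs which are simple points of $\cE$ satisfies the hypotheses of Proposition \ref{fern}.
\end{Prop}

\begin{proof}
Let $y=(\rho,\delta)\in\cS$. Its leaf is smooth of dimension $e$. By Corollary \ref{cor}(2) and \eqref{dim}, it coincides with $\cE_y$ near $y$. This gives the first hypothesis.

Let $\delta'$ be the parameter of the $i$-th twin of $y$, and put $k=\kappa_i-\kappa_{i+1}$. Let $m$ have entries $k,-k$ in positions $i,i+1$ and zeros elsewhere. The usual exact sequence for the locally algebraic vectors in a principal series of $\GL_2(\Q_p)$ induces exact sequences
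\begin{gather*}
0\to\Pi\to\PS(\delta)\to\PS(\delta x^{-m})\to0,\\
0\to\Pi'\to\PS(\delta')\to\PS(\delta'x^{-m})\to0.
\end{gather*}
The representations $\Pi$ and $\Pi'$ are induced from locally algebraic representations of the same Levi subgroup. These differ only in the order of the two characters defining a smooth principal series of $\GL_2(\Q_p)$. That principal series is irreducible since $\delta$ is generic, so $\Pi\simeq\Pi'$. By Corollary \ref{cor}(1), the eigensystem $\rho$ does not occur in the homology of either quotient. Hence $\bH_*(\delta)_\rho\simeq\bH_*(\delta')_\rho$, and the twin is a simple point of $\cE$.
\end{proof}

\section{Proof of Main Results}\label{s4}

It remains to show that $\cS$ is not empty. Let $K$ be the subfield of $\Q(\mu_p)$ of degree $n$. It is a CM field, since $\nu$ is odd, and $\bar\rho$ is the regular representation of $\op{Gal}(K/\Q)$. Let $\sigma$ generate this group, let $h_K$ be the class number, and let $\mathfrak{p}$ be the prime above $p$. For an ideal $\mathfrak{b}$ with $\mathfrak{b}^{h_K}=(b)$, set
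\[\Psi(\mathfrak{b})=\prod_{j=1}^{n/2}\sigma^j\left(b/\bar b\right)^{L\cdot4^j},\qquad L=2(p-1)p^r.\]
If $b$ is a unit or generates a power of $\mathfrak{p}$, then $b/\bar b=\pm1$. So $\Psi$ is an algebraic Hecke character of conductor one, and $\Psi(\mathfrak{p})=1$. We also write $\Psi$ for the associated character of the open subgroup $\GK$ of $\GQ$, with values in $K_\mathfrak{p}^\times$. It tends to $1$ as $r\to\infty$. Put
\[\rho_0=\op{Ind}_K^\Q\Psi.\]
Its Hodge--Tate weights are the distinct integers $\pm h_KL4^j$, which we list as $k_1>\dots>k_n$. In particular $\rho_0$ is absolutely irreducible. Its traces of Frobenius are rational, since $\Psi(\sigma\mathfrak{b})=\sigma\Psi(\mathfrak{b})$. Thus $\rho_0\in\X(\Q_p)$. After extending scalars to $K_\mathfrak{p}$, we have
\begin{equation}\label{ad}
H^*(\GQ,\op{Ad}\rho_0)=\bigoplus_{\tau\in\op{Gal}(K/\Q)}H^*(\GK,\Psi/\Psi^\tau).
\end{equation}

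\begin{Th}\label{start}
Let $r$ be large, and let $\eta_1,\dots,\eta_n$ be the characters of $\op{Gal}(K_\mathfrak{p}/\Q_p)$ in any order. Put $\delta_i=x^{k_i}\eta_i$. Then $y=(\rho_0,\delta)$ is admissible and is a simple point of $\cE$.
\end{Th}

\begin{proof}
We treat the $n!$ orderings together.

\textit{Step 1: $H^2$ vanishes.} Let $\mathcal{O}$ be the ring of integers of $K_\mathfrak{p}$. Leopoldt's conjecture holds for $K$ \cite{Brumer}, so $H^2(\GK,\mathcal{O})$ is killed by some $p^c$. If a character $\phi$ is trivial modulo $p^{c+1}$, then $H^2(\GK,\mathcal{O}(\phi))/p^{c+1}=H^2(\GK,\mathcal{O}/p^{c+1})$ is killed by $p^c$. Hence $H^2(\GK,\mathcal{O}(\phi))$ is finite. For large $r$, \eqref{ad} gives $H^2(\GQ,\op{Ad}\rho_0)=0$.

\textit{Step 2: the triangulations.} The Weil--Deligne representation of $\rho_0$ at $p$ is $\bigoplus\eta_i$. The space $D_{\op{dR}}(\rho_0)$ has rank one over $K_\mathfrak{p}$. Choose a uniformizer $\varpi$ with $\varpi^n\in\Q_p$. The lines belonging to the $\eta_i$ are spanned by $\varpi^av$, for $0\leq a<n$, where $v$ is a crystalline period of $\Psi$. The Hodge filtration is split by the $n$ embeddings of $K_\mathfrak{p}$. Up to scaling, the matrix relating these two bases is $(\zeta^{aj})$, with $\zeta$ a primitive $n$-th root of unity. By the choice of exponents in $\Psi$, the embeddings $\sigma^j$ which carry the $i$ largest weights form an interval in $\Z/n$. So the relevant minors are Vandermonde determinants, and every ordering of the lines gives a flag in general position with the Hodge filtration. The resulting triangulation has parameter $\delta$, which is generic and $\Q_p$-valued. Thus $y$ is a trianguline pair.

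Exchanging $\eta_i$ and $\eta_{i+1}$ shows that $D_i$ has the saturated submodule $\cR(x^{k_i-k_{i+1}}\delta_{i+1})$. So $D_i$ is non-split, and the exchange gives the $i$-th twin.

\textit{Step 3: $y$ is simple.} By automorphic induction \cite{AC}, $\rho_0$ is attached to a regular algebraic cuspidal representation $\pi$ of $\GL_n(\mathbb{A})$ which is unramified outside $p$. The Jacquet module of $\pi_p$ is a sum of $n!$ distinct characters. Consider the generalized eigenspace of $y$ in overconvergent homology of level $I$. In the locally analytic BGG resolution \cite{Jones}, the other terms have parameters $\delta x^{-m}$ with $m\succeq0$ and $m\neq0$. They contribute nothing, by Corollary \ref{cor}(1). So the eigenspace is classical.

By \cite{Franke} and strong multiplicity one, only $\pi$ contributes to it. By \cite[Lemme 3.14]{Clozel}, it has dimension $\binom{\ell_0}{j}$ in degree $q_0+j$. The Koszul complex of the $n$ operators $U_i-1$ now shows that $y$ is simple. Moreover, $\bH_{q_0}$ is cyclic over weight space near $y$, so $\cE_y$ embeds in weight space. By \eqref{dim} and Corollary \ref{cor}(2), the map $d\kappa=(d\kappa_1,\dots,d\kappa_n)$ has rank at least $e$ on $V(\g_0)$.

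\textit{Step 4: the weights.} Twisting by a character $\eta$ of $\op{Gal}(K/\Q)$ fixes $\rho_0$ and preserves Sen weights. It acts on the $\tau$-summand of \eqref{ad} by $\eta(\tau)^{\pm1}$. So $d\kappa$ kills the summands with $\tau\neq1$. By Leopoldt's conjecture, the remaining summand has dimension $e$ and is spanned by logarithms of algebraic Hecke characters. Therefore $d\kappa(V)$ lies in the $e$-dimensional space
\[W=\{(a_j)\mid a_j+a_{n+1-j}\text{ is independent of }j\}.\]
By Step 3, $d\kappa(V(\g_0))=W$. This implies condition (3) of Definition \ref{adm}.

\textit{Step 5: transversality.} We show by induction on $h$ that $V(\g_{h,i})\neq V(\g_h)$ for every ordering and every $i\leq n-h-1$. This implies that $V\to H^1(\g/\g_0)$ is surjective. Use primes for the $i$-th twin.

For $h=0$, Step 4 gives $v\in V(\g'_0)$ with $d\kappa_i(v)\neq d\kappa_{i+1}(v)$. Then $o(v)\neq0$ by Lemma \ref{formula}. For $h\geq1$, put $j=i+h+1$. By induction there is $v\in V(\g'_{h-1,i+1})$ which is not in $V(\g'_{h-1})$. Under \eqref{string}, its class spans the line defined by $\cF'$ in $H^1(\Hom(D_i,\gr_j))$, and is zero in the other summand. Since $k_j-k_{i+1}<0$, this line differs from the one defined by $\cF$, by Lemma \ref{twin}. Hence $v$ lies in $V(\g_{h,i})$ but not in $V(\g_h)$.
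\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{start}, $\rho_0$ is $p$-adically automorphic, so $\fm$ exists. By Fact \ref{galois}, the kernel of $R\to\TT_\fm^{\op{red}}$ vanishes on the set $\cS$ of Proposition \ref{spread}. By Proposition \ref{fern}, it vanishes on a neighbourhood of $\rho_0$ in $\X$. There $\X$ is smooth of dimension $1+n^2/2$. So the kernel vanishes on the irreducible component of $\op{Spec}R$ through $\rho_0$, which has dimension $2+n^2/2$. This proves (1).

For (2), we find representations with open image near $\rho_0$. Write $\rho_0|_{\GK}=\bigoplus\Psi_a$, where $\Psi_a$ has weight $k_a$ at a fixed embedding. A class $v\in V$ has entries $v_{ab}\in H^1(\GK,\Psi_a/\Psi_b)$. For $a\neq b$ this space has dimension $n/2\geq2$. By the choice of weights, the character $\Psi_a/\Psi_b$ occurs only at the positions $(a,b)$ and $(n+1-b,n+1-a)$. These positions belong to summands $\tau$ and $\tau^{-1}$ of \eqref{ad}. If $\tau=\tau^{-1}$, then $\tau$ is complex conjugation and the two positions are equal. Thus a general $v\in V$ has nonzero trace, and its off-diagonal entries belonging to any one character are linearly independent.

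These entries remain independent on $\ker\rho_0$, since $\GK/\ker\rho_0$ is abelian and $\Psi_a\neq\Psi_b$. The span of $v(\ker\rho_0)$ is stable under $\GK$. After extension of scalars it therefore contains every root space, so its brackets span $\mathfrak{sl}_n$.

Choose an analytic curve $s\mapsto\rho_s$ in $\X(\Q_p)$ through $\rho_0$ with tangent vector $v$. For $g\in\ker\rho_0$, we have $s^{-1}\log\rho_s(g)\to v(g)$ as $s\to0$. So for small $s\neq0$, the Lie algebra of the image of $\rho_s$ contains $\mathfrak{sl}_n$. The determinant of $\rho_s$ has infinite order, since $\det\rho_0$ has finite order and $\op{tr}v\neq0$. These $\rho_s$ have open image, are pairwise non-isomorphic, and are $p$-adically automorphic by the first part of the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The characters in $\op{Ad}\bar\rho$ are the $\bar\chi^{j\nu}$, and none of them equals $\bar\chi$. By the duality argument of \cite[\S3]{Ray}, the hypothesis gives $H^2(\GQ,\op{Ad}\bar\rho)=0$. So the framed deformation ring $R^\square$ of $\bar\rho$ is a power series ring over $\Z_p$.

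Let $\mathfrak{q}$ be a prime of $R$ with $\dim R/\mathfrak{q}=1$. Over a finite extension of the fraction field of $R/\mathfrak{q}$, the pseudocharacter is the trace of a continuous representation. After a further ramified extension, this representation has a lattice with semisimple reduction, which must be $\bar\rho$. Hence $\mathfrak{q}$ is in the image of $\op{Spec}R^\square$. Such primes are dense in $\op{Spec}R$, so $\op{Spec}R$ is irreducible. The result now follows from Theorem \ref{main}(1).
\end{proof}

\end{document}
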